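\documentclass[a4paper,UKenglish,cleveref,autoref,thm-restate]{lipics-v2021}

\newcommand{\mim}{\operatorname{mim}}
\newcommand{\him}{\operatorname{him}}
\newcommand{\mimsup}{\operatorname{mimsup}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\Z}{\mathbb{Z}}

\title{Undecidability of Sperner Capacity and of the Number of States per Cut Edge}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Undecidability of Sperner Capacity}
\authorrunning{Claude}
\hideLIPIcs
\nolinenumbers
\ccsdesc[100]{Theory of computation~Parameterized complexity and exact algorithms}
\keywords{Cutwidth, representative sets, mimsup, Sperner capacity, undecidability, word problem}

\begin{document}
\maketitle

\begin{abstract}
Dynamic programming on graphs of small cutwidth stores a set of states for every cut. For homomorphism problems, Groenland et al.~[ICALP 2024] showed that the number of states needed per cut edge is $\mimsup(A)$, the growth rate of the largest induced matching in the Kronecker powers of a 0/1 matrix $A$. They left open whether this parameter is decidable.

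We show that it is not. For every fixed integer $r\ge 3$, deciding whether $\mimsup(A)\le r$ is $\Pi^0_1$-complete, while for $r\le 2$ it takes polynomial time. It follows that no algorithm decides whether a given digraph has Sperner capacity at most $3$. Sperner capacity is the directed version of Shannon capacity, and to our knowledge its decidability was open as well. The same conclusion holds for the capacity of a memoryless channel under mismatched decoding.

Our reduction has a parallel in the analysis of \textsc{Triangle Packing} by Bojikian, Chekan, and Kratsch~[2025], in which a tree-shaped piece of a cut carries more states than its edges pay for. We construct matrices for which such a surplus is produced by a disc with a prescribed boundary, and we show that there is no surplus when the disc does not exist. The existence of the disc is an instance of the word problem for groups.
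\end{abstract}

\section{Introduction}

Most algorithms for graphs of small width sweep over a decomposition and keep, at each point, a table of \emph{states} that summarize the partial solutions found so far. The growth rate of this table usually becomes the base of the running time. Beginning with Lokshtanov et al.~\cite{LMS}, these bases have been determined for many problems parameterized by treewidth, and for entire families of problems. For list homomorphisms to a fixed graph $H$, for instance, the base is an explicit invariant that can be computed from $H$~\cite{OPR}.

The \emph{cutwidth} of an ordering of the vertices is the largest number of edges between a prefix and the remaining suffix. For this parameter one counts states per cut edge, and the answers are less predictable. Coloring needs two states per edge, whatever the number of colors~\cite{JN}. Bojikian, Chekan, and Kratsch~\cite{BCK} obtained the values $1+\sqrt2$ for \textsc{Hamiltonian Cycle} and $\sqrt[3]{3}$ for \textsc{Triangle Packing}. The matching lower bounds on running time in these works assume the Strong Exponential Time Hypothesis, and a refutation of even the weaker Exponential Time Hypothesis has since been announced~\cite{ETH}. The numbers of states are combinatorial quantities that do not depend on either hypothesis, and all results below are unconditional.

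Groenland, Mannens, Nederlof, Piecyk, and Rz\k{a}\.zewski~\cite{GMNPR} found the general form of this count for homomorphism problems. Let a 0/1 matrix $A$ record which pairs of values may appear at the two ends of an edge. Compatibility across $k$ disjoint edges is then described by the Kronecker power $A^{\otimes k}$. The number of partial solutions that one may have to keep is $\mim(A^{\otimes k})$, the size of a largest induced matching in this power. So the number of states per edge is
\[
 \mimsup(A)=\sup_{k\ge1}\,\mim(A^{\otimes k})^{1/k}.
\]
Groenland et al.\ conjecture that this parameter, after a standard preprocessing of the target graph, is the optimal base. They point out that it is not even known whether determining it is decidable. We answer this question.

\begin{theorem}\label{thm:main}
Let $r$ be a fixed positive integer. Given a 0/1 matrix $A$, the problem of deciding whether $\mimsup(A)\le r$ is $\Pi^0_1$-complete, and hence undecidable, if $r\ge3$. It is solvable in polynomial time if $r\le2$.
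\end{theorem}

Questions of this kind have a longer history in zero-error information theory. The \emph{Sperner capacity} $\Sigma(D)$ of a digraph $D$ is the growth rate of the largest set of words over $V(D)$ in which every ordered pair of distinct words forms an arc in some coordinate. Gargano, K\"orner, and Vaccaro~\cite{GKV} developed this generalization of Shannon capacity~\cite{Shannon} and used it to solve problems in extremal set theory. Since $\mimsup$ is the Sperner capacity of a suitable digraph, we obtain our second result.

\begin{theorem}\label{thm:sperner}
For every fixed integer $r\ge3$, the problem of deciding whether a given finite digraph $D$ satisfies $\Sigma(D)\le r$ is $\Pi^0_1$-complete.
\end{theorem}

\Cref{tab:results} lists these results together with a consequence for mismatched decoding. They concern exact comparison with a threshold, and they do not rule out approximation to any prescribed precision. Our digraphs are not symmetric, so we do not settle the corresponding question for the Shannon capacity of undirected graphs.

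\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|}
\hline
Input & Question & Complexity\\
\hline
0/1 matrix $A$ & $\mimsup(A)\le r$, for $r\le 2$ & polynomial time\\
0/1 matrix $A$ & $\mimsup(A)\le r$, for $r\ge 3$ & $\Pi^0_1$-complete\\
digraph $D$ & $\Sigma(D)\le r$, for $r\ge 3$ & $\Pi^0_1$-complete\\
channel and decoding metric & capacity at most $\log 3$ & undecidable\\
\hline
\end{tabular}
\caption{The results of this paper. In each row, $r$ is a fixed positive integer.}
\label{tab:results}
\end{table}

\subparagraph{Technical contribution}
The reduction has a parallel in the way $Z$-cuts arise in~\cite{BCK}. There, a cut is split into connected pieces, and the states of a piece are charged to its $m$ edges. Two edges normally pay for one vertex of the bag, which gives at most $\sqrt2^{\,m}$ states. This count can fail only if the piece is a tree, because a tree has one more vertex than it has edges. It does fail for the $Z$-cut, a path with three edges and three states, and placing many $Z$-cuts side by side turns this small excess into a larger base. Thus the validity of a charging bound can depend on the existence of a single contractible piece, whose Euler characteristic supplies the excess. Our reduction shows a similar effect one dimension higher, for discs, where the existence question becomes undecidable. We use no theorem of~\cite{BCK}.

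From a word $w$ in a finitely presented group we build a matrix $A$ for which the natural charging bound is three states per edge. If $w$ is trivial, then it bounds a disc, which we close up to a triangulated sphere with one defective edge. From the sphere we obtain a triangular submatrix of $A\otimes B$, for an auxiliary matrix $B$, whose size exceeds the charging bound by $|V|-|E|+|F|-1=1$.

The main obstacle is that $B$ depends on the disc, whose size has no computable bound. Hence $B$ cannot be a part of the instance. We overcome this by choosing $B$ as a product of two incidence matrices of complete graphs, and by showing that every such matrix occurs inside a power of $A$ without any loss in the count. Exactness is essential here, since the surplus is a single state.

If $w$ is not trivial, we must exclude a surplus in every power of $A$. The usual tool is rank over a field, but no such argument can suffice (\cref{cor:support}). We factor $A$ over a group ring instead and use von Neumann dimension.

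\subparagraph{Related Work}
Rank bounds for Shannon capacity are due to Haemers~\cite{Haemers}. They were applied to Sperner capacity by Calderbank et al.~\cite{CFGLS} and Blokhuis~\cite{Blokhuis}, and to cutwidth by Jansen and Nederlof~\cite{JN}. Our upper bound is in the spirit of the fractional~\cite{Blasiak,BukhCox} and tracial~\cite{GGL} versions of the Haemers bound. The parameter $\mimsup$ is also the two-dimensional case of the asymptotic induced matching number~\cite{AVZ}. Alon and Lubetzky~\cite{AL} showed that no fixed number of powers approximates Shannon capacity. Undecidability results in information theory are known for channels with memory~\cite{EPG} and for network coding~\cite{Li}.

Our matrices are non-incidence matrices of partial Dowling geometries~\cite{Dowling}. Encoding group presentations in this way is due to K\"uhne and Yashfe~\cite{KY}, who used it to prove that multilinear representability of matroids is undecidable; see also~\cite{KPY}. The closest earlier result we know is by B\'erczi et al.~\cite{BGILPS}. They characterize representability over skew fields by the existence of iterated matroid tensor products with $U_{2,3}$, and deduce that this existence is undecidable. Their work suggested the use of $U_{2,3}$, which is our matrix $K$. Their arguments rely on a submodular rank function on the product, which a bound on induced matchings does not provide, so we construct an explicit triangular submatrix. Proofs of incidence theorems by gluing faces into a closed surface appear in~\cite{RG,FP}.

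\subparagraph{Organization}
\Cref{sec:prelim} fixes the notation. In \cref{sec:systems} we define the matrices and prove an upper and a lower bound for them. \Cref{sec:mimsup} contains the reduction from the word problem and the proof of \cref{thm:main}. \Cref{sec:sperner} treats Sperner capacity and mismatched decoding, and \cref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$ and $[n]_0=[n]\cup\{0\}$. Unless stated otherwise, a \emph{matrix} is a finite 0/1 matrix. The Kronecker product is given by $(A\otimes B)((x,x'),(y,y'))=A(x,y)B(x',y')$, and $A\oplus B$ is the block-diagonal matrix with blocks $A$ and $B$. A column $y$ \emph{kills} a row $x$ if $A(x,y)=0$. The class $\Pi^0_1$ consists of the complements of recursively enumerable sets, and completeness refers to many-one reductions.

\subparagraph{Ladders}
A \emph{ladder} of length $N$ in $A$ is a sequence $(x_1,y_1),\dots,(x_N,y_N)$ of row--column pairs, called \emph{rungs}, such that $A(x_i,y_i)=1$ for all $i$ and $A(x_i,y_j)=0$ for all $i<j$. In words, every column kills all earlier rows. It is an \emph{induced matching} if $A(x_i,y_j)=0$ for all $i\neq j$. The largest lengths of a ladder and of an induced matching are denoted by $\him(A)$ and $\mim(A)$; in~\cite{GMNPR} ladders are called half-induced matchings. Given ladders of lengths $s$ in $A$ and $t$ in $B$, the pairs of their rungs in lexicographic order form a ladder of length $st$ in $A\otimes B$. We call it their \emph{product}.

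The following fact is from~\cite{GMNPR}. We include its short proof.

\begin{lemma}\label{lem:him}
For every matrix $A$ we have $\mimsup(A)=\sup_{k\ge1}\him(A^{\otimes k})^{1/k}$.
\end{lemma}

\begin{proof}
One inequality follows from $\mim\le\him$. For the other, take a ladder of length $N\ge1$ in $A^{\otimes k}$. At least $N^m/(mN)$ words in $[N]^m$ have the same sum. Of any two distinct such words, each is smaller than the other in some coordinate. The corresponding tuples of rungs therefore form an induced matching in $A^{\otimes km}$. Letting $m$ grow gives $\mimsup(A)\ge N^{1/k}$.
\end{proof}

\subparagraph{Representative sets}
Let $\mathcal F$ be a set of rows of $A^{\otimes k}$. A subset $\mathcal F'\subseteq\mathcal F$ \emph{represents} $\mathcal F$ if every column that has a one in a row of $\mathcal F$ has a one in a row of $\mathcal F'$. In a minimal such subset every row has a private column, so its size is at most $\mim(A^{\otimes k})$. The rows of an induced matching are represented by no proper subset. Hence $\mimsup(A)\le r$ holds exactly if, for every $k$, every family of partial solutions on $k$ cut edges is represented by at most $r^k$ of its members.

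\subparagraph{Groups}
A group is \emph{torsion-free} if every element other than $1$ has infinite order. We write $\Z G$ and $\mathbb RG$ for group rings. Our reduction starts from the Novikov--Boone theorem in the following form.

\begin{theorem}[{\cite{Boone}, see \cite[Chapter~12]{Rotman}}]\label{thm:boone}
There is a finitely presented torsion-free group $\Gamma_0$ such that the halting problem many-one reduces to the set of words that represent $1$ in $\Gamma_0$.
\end{theorem}

The group constructed in~\cite{Rotman} is torsion-free because it arises from an infinite cyclic group by HNN extensions and a free product with a free group, and these operations create no torsion~\cite[Chapter~IV]{LS}.

\section{Triple Systems}\label{sec:systems}

A triple system is a partial multiplication table that may or may not come from a group.

\begin{definition}\label{def:system}
A \emph{triple system} $(S,T)$ consists of a finite set $S$ of \emph{symbols} and a non-empty set $T\subseteq S^3$. We write the triples as $\tau=(\tau_{12},\tau_{23},\tau_{13})$. A \emph{realization} in a group $G$ is an injective map $S\to G$ under which $\tau_{12}\tau_{23}=\tau_{13}$ holds for all $\tau\in T$.

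The matrix $A=A(S,T)$ has the rows $b_1,b_2,b_3$ and $p_{ij}(s)$ for $1\le i<j\le3$ and $s\in S$. Its columns are $\kappa_1,\kappa_2,\kappa_3$ and the triples $\tau\in T$. Its entries are given by
\begin{align*}
A(b_i,\kappa_l)=1&\iff l=i, & A(b_i,\tau)&=1,\\
A(p_{ij}(s),\kappa_l)=1&\iff l\in\{i,j\}, & A(p_{ij}(s),\tau)&=1\iff s\neq\tau_{ij}.
\end{align*}
\end{definition}

One can picture $b_1,b_2,b_3$ as the corners of a triangle, $\kappa_l$ as the side opposite to $b_l$, and $p_{ij}(s)$ as a point on the side through $b_i$ and $b_j$. A triple is a line that meets each side in one point, and the zeros of $A$ are the incidences. The three pairs $(b_i,\kappa_i)$ form an induced matching, so $\mimsup(A)\ge3$.

\subsection{Upper Bound}

In this subsection we prove the following.

\begin{theorem}\label{thm:upper}
If $(S,T)$ has a realization in a torsion-free group, then $\mimsup(A(S,T))=3$.
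\end{theorem}

\begin{definition}
An \emph{$r$-factorization} of a matrix $A$ over a group $G$ assigns vectors $u(x),v(y)\in(\Z G)^r$ to the rows $x$ and the columns $y$ such that $u(x)\cdot v(y)=\sum_{i}u(x)_iv(y)_i$ is
\begin{itemize}
\item zero if $A(x,y)=0$, and
\item of the form $\pm g$ or $g-h$, with distinct $g,h\in G$, if $A(x,y)=1$.
\end{itemize}
\end{definition}

For a group $\Pi$, the ring $\mathbb R\Pi$ acts by left multiplication on the Hilbert space $\ell^2(\Pi)$ of square-summable functions on $\Pi$, and these operators are bounded. We need one standard property of von Neumann dimension (see~\cite[Chapter~1]{Lueck}), which has a short direct proof.

\begin{lemma}\label{lem:dimension}
If an $R\times N$ matrix $Y$ over $\mathbb R\Pi$ defines an injective map $\ell^2(\Pi)^N\to\ell^2(\Pi)^R$, then $N\le R$.
\end{lemma}

\begin{proof}
After scaling, $Y$ has norm at most one. Its adjoint $Y^*$ is again a matrix over $\mathbb R\Pi$, obtained by transposing and inverting all group elements. For a square matrix $Z$ over $\mathbb R\Pi$, let $\tr Z$ be the sum of the coefficients of $1\in\Pi$ in the diagonal entries. Then $\tr(ZZ')=\tr(Z'Z)$, also for rectangular $Z,Z'$. Moreover, $\tr Z=\sum_i\langle Z\delta_i,\delta_i\rangle$, where $\delta_i$ is the indicator function of $1\in\Pi$ in the $i$th component. As $\tr((Y^*Y)^j)=\tr((YY^*)^j)$ for $j\ge1$, the binomial theorem gives
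\[
 \tr\big((I_N-Y^*Y)^m\big)-\tr\big((I_R-YY^*)^m\big)=N-R\qquad\text{for all }m\ge1 .
\]
The second trace is non-negative because $I_R-YY^*$ is positive semidefinite. By the spectral theorem, $(I_N-Y^*Y)^m$ converges strongly to the projection onto $\ker(Y^*Y)=\ker Y=\{0\}$. So the first trace tends to zero, and $N-R\le0$.
\end{proof}

\begin{lemma}\label{lem:factorization}
If $A$ has an $r$-factorization over a torsion-free group $G$, then $\mimsup(A)\le r$.
\end{lemma}

\begin{proof}
Fix $k$ and let $\Pi=G^k$. For $a\in\Z G$, let $a^{(l)}\in\Z\Pi$ be its image under the inclusion of the $l$th factor. For a row $x=(x_1,\dots,x_k)$ of $A^{\otimes k}$, define $U(x)\in(\Z\Pi)^{r^k}$ by $U(x)_{(i_1,\dots,i_k)}=\prod_l u(x_l)_{i_l}^{(l)}$. Define $V(y)$ from $v$ in the same way. Different factors of $\Pi$ commute, so
\[
 U(x)\cdot V(y)=\prod_{l\in[k]}\big(u(x_l)\cdot v(y_l)\big)^{(l)} .
\]
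This product is zero if $A^{\otimes k}(x,y)=0$. Otherwise it acts injectively on $\ell^2(\Pi)$. Indeed, each factor is $\pm g$ or $g(1-\gamma)$, where $g,\gamma\in\Pi$ and $\gamma$ has infinite order. A function annihilated by $1-\gamma$ is constant on the infinite cosets $\langle\gamma\rangle z$, so it is zero if it is square-summable.

Now take a ladder of length $N$ in $A^{\otimes k}$. Let $X$ be the $N\times r^k$ matrix formed by the vectors $U(x)$ of its rows, and let $Y$ be the $r^k\times N$ matrix formed by the vectors $V(y)$ of its columns. Then $XY$ is triangular with injective diagonal entries, so it is injective. Hence $Y$ is injective, and $N\le r^k$ by \cref{lem:dimension}.
\end{proof}

\begin{lemma}\label{lem:three}
If $(S,T)$ has a realization in $G$, then $A(S,T)$ has a $3$-factorization over $G$.
\end{lemma}

\begin{proof}
Identify the symbols with their images in $G$, and let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the unit vectors. Put
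\[
 u(b_i)=\mathbf e_i,\qquad u(p_{ij}(s))=\mathbf e_i-s\,\mathbf e_j,\qquad
 v(\kappa_l)=\mathbf e_l,\qquad v(\tau)=(\tau_{13},\tau_{23},1).
\]
Every product that involves some $b_i$ or $\kappa_l$ is $0$ or $\pm g$, as required. The products of $p_{12}(s)$, $p_{23}(s)$, and $p_{13}(s)$ with $\tau$ are $\tau_{12}\tau_{23}-s\tau_{23}$, $\tau_{23}-s$, and $\tau_{13}-s$, respectively. Each is a difference of two group elements, and these coincide exactly if $s$ is the corresponding entry of $\tau$.
\end{proof}

\begin{proof}[Proof of \cref{thm:upper}]
\Cref{lem:three,lem:factorization} give $\mimsup(A(S,T))\le3$. The opposite inequality was noted after \cref{def:system}.
\end{proof}

\subsection{Lower Bound}

We now describe the piece that produces a surplus.

\begin{definition}
A \emph{sphere} over $(S,T)$ is a connected simple plane graph $\Delta$ in which every face, including the outer one, is bounded by a triangle. It comes with a proper coloring $\col\colon V(\Delta)\to[3]$ and a triple $\tau^f\in T$ for every face $f$. If an edge $e$ of $f$ has end colors $i<j$, its \emph{label in $f$} is $\tau^f_{ij}$, and we write $p(f,e)=p_{ij}(\tau^f_{ij})$. The sphere is \emph{defective} if exactly one edge has different labels in its two faces.
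\end{definition}

\begin{theorem}\label{thm:lower}
If there is a defective sphere over $(S,T)$, then $\him(A(S,T)^{\otimes k})>3^k$ for some $k$. In particular, $\mimsup(A(S,T))>3$.
\end{theorem}

Throughout this subsection, $A=A(S,T)$. We first set up the bookkeeping, then find the auxiliary matrices inside the powers of $A$, and finally build the long ladder.

\subsubsection*{Passing on a surplus}

\begin{definition}
A \emph{budgeted matrix} is a pair $(B,\beta)$ with an integer $1\le\beta\le\him(B)$. It has a \emph{surplus} if $\him(B)>\beta$. For budgeted matrices with $\beta\le\mu$, we write $(B,\beta)\preceq(M,\mu)$ if
\begin{itemize}
\item there are maps $\varphi$ on rows and $\psi$ on columns with $M(\varphi(x),\psi(y))=B(x,y)$ for all $x,y$, and
\item $M$ has a ladder of length $\mu-\beta$, called the \emph{padding}, whose columns kill all rows $\varphi(x)$.
\end{itemize}
\end{definition}

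\begin{lemma}\label{lem:order}
The relation $\preceq$ has the following properties.
\begin{enumerate}
\item If $(B,\beta)\preceq(M,\mu)$ and $(B,\beta)$ has a surplus, then so does $(M,\mu)$.
\item It is transitive.
\item If $(B,\beta)\preceq(M,\mu)$ and $(B',\beta')\preceq(M',\mu')$, then $(B\otimes B',\beta\beta')\preceq(M\otimes M',\mu\mu')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of any ladder of $B$, followed by the padding, is a ladder of $M$. This gives the first claim. For the second, compose the maps, and take as padding the image of the first padding followed by the second one.

For the third, let $(N,\nu)$ be any budgeted matrix. Then $(B\otimes N,\beta\nu)\preceq(M\otimes N,\mu\nu)$: use the identity maps on $N$, and take the product of the padding with a ladder of length $\nu$ in $N$. The same holds with the factors exchanged. So we can replace one factor at a time and apply transitivity.
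\end{proof}

\subsubsection*{Auxiliary matrices}

Let $K$ be the matrix with rows and columns $\{-,0,+\}$ and with $K(x,y)=1$ exactly if $x\ne y$. For a set $U$ with $|U|\ge3$, let $C_U$ be the incidence matrix of the complete graph on $U$. Its rows are the elements of $U$, its columns are the two-element subsets, and an entry is one if the element belongs to the subset. For a fixed $*\in U$, the pairs $(x,\{x,*\})$ with $x\ne *$ form an induced matching. So $(C_U,|U|-1)$ is a budgeted matrix, and the case $|U|=3$ is a copy of $(K,2)$.

\begin{lemma}\label{lem:K}
We have $(K,2)\preceq(A,3)$.
\end{lemma}

\begin{proof}
Fix $\tau\in T$. The rows $b_1,b_2,p_{12}(\tau_{12})$ and the columns $\kappa_2,\kappa_1,\tau$ form a copy of $K$. The column $\kappa_3$ kills these three rows, so $(b_3,\kappa_3)$ serves as padding.
\end{proof}

\begin{lemma}\label{lem:C}
If $|U|=t+2$ with $t\ge1$, then $(C_U,t+1)\preceq(A^{\otimes t},3^t)$.
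\end{lemma}

\begin{proof}
By \cref{lem:order,lem:K} it suffices to show $(C_U,t+1)\preceq(K^{\otimes t},2^t)$. Let $U=[t+1]_0$. For $h\in U$, for $j<j'$ in $U$, and for $i\in[t]$, define
\[
 \varphi(h)_i=\operatorname{sign}(h-i),\qquad
 \psi(\{j,j'\})_i=\begin{cases}-&\text{if } i=j,\\ +&\text{if } i=j',\\ 0&\text{otherwise.}\end{cases}
\]
An entry of $K^{\otimes t}$ is one exactly if the two words differ in every position. If $h\in\{j,j'\}$, they do: the word $\varphi(h)$ is not $-$ at position $j$, not $+$ at position $j'$, and not $0$ at any other position. Suppose that $h\notin\{j,j'\}$. If $h\in[t]$, both words are $0$ at position $h$. If $h=0$, then $j\in[t]$ and both words are $-$ at position $j$. If $h=t+1$, then $j'\in[t]$ and both words are $+$ at position $j'$. So $\varphi$ and $\psi$ preserve all entries.

For the padding, take the words $z\in\{-,+\}^t$ that have $z_i=+$ and $z_{i'}=-$ for some $i<i'$. There are $2^t-(t+1)$ of them, and the pairs $(-z,z)$ form an induced matching. Each such column $z$ kills every row $\varphi(h)$, since the two words agree at position $i$ if $h>i$, and at position $i'$ if $h\le i$.
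\end{proof}

\subsubsection*{From a sphere to a ladder}

Fix a defective sphere $\Delta$ with vertex set $V$, edge set $E$, and face set $F$. Let $V_1,V_2,V_3$ be its color classes. Let $e_0$ be the edge with two different labels, and let $f_0,f_1$ be its faces. For $e\ne e_0$, the row $p(f,e)$ is the same for both faces $f$ of $e$, and we denote it by $p(e)$.

Put $P=V_1\cup V_3$ and $Q=V_2\cup V_3$. We call the elements of $P\times Q$ \emph{cells}, and the elements of the disjoint union of $P$ and $Q$ \emph{nodes}. Thus a vertex of color $3$ gives two nodes, both of color $3$, and every cell has two nodes as its \emph{ends}. There are three kinds of cells.
\begin{itemize}
\item For $u\in V_1$, $v\in V_2$, and $z\in V_3$, we identify edges $uv$, $uz$, and $vz$ of $\Delta$ with the cells $(u,v)$, $(u,z)$, and $(z,v)$. Distinct edges give distinct cells because $\Delta$ is simple.
\item The cells $(z,z)$ with $z\in V_3$ are \emph{diagonal}.
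\item All other cells are \emph{idle}.
\end{itemize}
The non-idle cells are the edges of a bipartite graph $\widehat\Delta$ on the nodes. This graph is connected, since contracting the diagonal cells turns it into $\Delta$.

Let $B=C_{P\cup\{*\}}\otimes C_{Q\cup\{*\}}$, where $*$ is a new element. Every cell is a row of $B$. For a node $x$, let $\langle x\rangle$ be the row $(x,*)$ if $x$ is a node of $P$, and the row $(*,x)$ if it is a node of $Q$. For a cell $c=(x,y)$, let $[c]$ be the column $(\{x,*\},\{y,*\})$. For a face $f$ with vertices $u,v,z$ of colors $1,2,3$, let $[f]$ be the column $(\{u,z\},\{v,z\})$. Directly from the definitions, we get the following.

\begin{observation}\label{obs:B}
Among the rows of $B$ given by cells and nodes, the column $[c]$ has ones exactly at $c$ and at $\langle x\rangle$ for the two ends $x$ of $c$. The column $[f]$ has ones exactly at the three edges of $f$ and at the diagonal cell of its vertex of color $3$.
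\end{observation}

\begin{lemma}\label{lem:euler}
We have $\him(A\otimes B)\ge 3|P||Q|+1$.
\end{lemma}

\begin{proof}
Choose a spanning tree of $\widehat\Delta$ that contains $e_0$, and call the two ends of $e_0$ the \emph{root nodes}. For any other node $x$, let $c(x)$ be the first cell on the tree path from $x$ to $e_0$, and call its other end the \emph{parent} of $x$. If $c(x)$ is an edge of $\Delta$, let $\tau^x=\tau^f$ for a face $f$ of this edge. If $c(x)$ is diagonal, let $\tau^x\in T$ be arbitrary.

Likewise, choose a spanning tree of the dual graph of $\Delta$ that contains the dual of $e_0$. For a face $f\notin\{f_0,f_1\}$, let $e(f)$ be the edge crossed first by the tree path from $f$ to $\{f_0,f_1\}$, and call the face on its other side the \emph{parent} of $f$. For an edge $e$, let $i(e)$ be the smaller of its two end colors.

The ladder consists of the following five groups of rungs, in this order.
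\begin{center}
\begin{tabular}{|c|l|l|l|}
\hline
Group & One rung for each & Row & Column\\
\hline
1 & idle cell $c$ and $l\in[3]$ & $(b_l,c)$ & $(\kappa_l,[c])$\\
\hline
2 & edge $e\ne e_0$ & $(p(e),e)$ & $(\kappa_{i(e)},[e])$\\
\hline
3 & non-root node $x$ & $(b_{\col(x)},\langle x\rangle)$ & $(\tau^x,[c(x)])$\\
  & root node $x$ & $(b_{\col(x)},\langle x\rangle)$ & $(\kappa_{\col(x)},[e_0])$\\
\hline
4 & face $f_a$ with $a\in\{0,1\}$ & $(p(f_{1-a},e_0),e_0)$ & $(\tau^{f_a},[f_a])$\\
  & other face $f$ & $(b_{i(e(f))},e(f))$ & $(\tau^f,[f])$\\
\hline
5 & non-idle cell $c$ and color $l$ & $(b_l,c)$ & $(\kappa_l,[c])$\\
  & that occurs at neither end of $c$ & & \\
\hline
\end{tabular}
\end{center}
In group 3, every node comes before its parent, and the root nodes come last. In group 4, the faces $f_0,f_1$ come first, in this order, and every other face comes after its parent. The other groups are ordered arbitrarily.

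Each rung is a one of $A\otimes B$, by \cref{def:system} and \cref{obs:B}. For the rungs of $f_0$ and $f_1$, this uses that $e_0$ has different labels in these two faces.

It remains to check that every column kills all earlier rows. For each column we list the earlier rows whose $B$-entry is one, using \cref{obs:B}, and verify that their $A$-entry is zero.
\begin{enumerate}
\item For a column $(\kappa_l,[c])$ of group 1, these are rows $(b_{l'},c)$ with $l'\ne l$. They are killed by $\kappa_l$.
\item For a column of group 2, there are no such rows.
\item Consider the column $(\tau^x,[c(x)])$ of a non-root node. The other end of $c(x)$ is the parent of $x$, which comes later. So the only such row is $(p(e),e)$, in case $c(x)$ is an edge $e$, and $\tau^x$ kills $p(e)$ by its choice. Now consider the column of a root node $x$. Since $e_0$ has no rung in group 2, the only such row is that of the other root node $x'$. The two root nodes have different colors, so $\kappa_{\col(x)}$ kills $b_{\col(x')}$.
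\item For a column $(\tau^f,[f])$ of group 4, no such row lies in group 1 or 3. In group 2, they are the rows $(p(e),e)$ with $e$ an edge of $f$, and $\tau^f$ kills $p(e)=p(f,e)$. In group 4, the row of a face $f'\notin\{f,f_0,f_1\}$ has $B$-entry one only if $f$ is the parent of $f'$, and then it comes later. The rows of $f_0$ and $f_1$ have $B$-entry one only if $f\in\{f_0,f_1\}$. This leaves the row $(p(f_1,e_0),e_0)$ of $f_0$ against the column of $f_1$, and $\tau^{f_1}$ kills $p(f_1,e_0)$.
\item For a column $(\kappa_l,[c])$ of group 5, the second component of such a row is $c$, or $\langle x\rangle$ for an end $x$ of $c$. In groups 2 to 4, the first component is then of the form $b_i$ or $p_{ij}(s)$, where $i$ and $j$ are end colors of $c$. In group 5, it is $b_{l'}$ with $l'\neq l$. All of these are killed by $\kappa_l$.
\end{enumerate}
So the rungs form a ladder. The five groups have the sizes
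\[
 3\big(|P||Q|-|E|-|V_3|\big),\qquad |E|-1,\qquad |V|+|V_3|,\qquad |F|,\qquad |E|+2|V_3| .
\]
Their sum is $3|P||Q|+(|V|-|E|+|F|)-1$, which equals $3|P||Q|+1$ by Euler's formula.
\end{proof}

\begin{proof}[Proof of \cref{thm:lower}]
All color classes are non-empty, so $|P|,|Q|\ge2$. Let $k=|P|+|Q|-1$. By \cref{lem:C} and the third item of \cref{lem:order},
\[
 (A\otimes B,\ 3|P||Q|)\ \preceq\ \big(A\otimes A^{\otimes(|P|-1)}\otimes A^{\otimes(|Q|-1)},\ 3^k\big)=(A^{\otimes k},3^k).
\]
The left side has a surplus by \cref{lem:euler}, so the right side has one as well. \Cref{lem:him} then gives $\mimsup(A)>3$.
\end{proof}

\section{Mimsup}\label{sec:mimsup}

This section proves \cref{thm:main}. We begin with the undecidable thresholds.

\subsection{Thresholds Three and Above}

A realization has to be injective, and we cannot test which prefixes of a word are equal in $\Gamma_0$. We therefore pass to a slightly larger group in which the prefixes are visibly distinct.

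\subparagraph{The fixed data}
Let $\Gamma=\Gamma_0\times\Z^2$, where $\Gamma_0$ is the group of \cref{thm:boone} and $\Z^2$ has the generators $\xi,\eta$. This group is finitely presented and torsion-free. Let $\Lambda\subseteq\Gamma$ consist of $\xi^{\pm1}$, $\eta^{\pm1}$, and all elements $a\xi^{\pm1}$, where $a$ is a generator of $\Gamma_0$ or the inverse of one. Then $\Lambda$ is a finite generating set that is closed under inverses.

Being finitely presented does not depend on the finite generating set. So there is a finite set $\mathcal R$ of words over $\Lambda$, including all words $\lambda\lambda^{-1}$, with the following property: a word represents $1$ exactly if it can be turned into the empty word by inserting and deleting members of $\mathcal R$ as subwords. Let $\rho$ be the largest length of a word in $\mathcal R$. Let $S_0\subseteq\Gamma$ be the set of products of at most $\rho+1$ elements of $\Lambda$, and let $T_0=\{(a,b,c)\in S_0^3\colon ab=c\}$. These finite objects do not depend on the input, so they can be built into the reduction.

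\subparagraph{Construction}
Let $a_1\cdots a_n$ be a word over the generators of $\Gamma_0$ and their inverses, without loss of generality with $n\ge1$. Consider the word
\[
 s_1\cdots s_N=(a_1\xi)\cdots(a_n\xi)\ \eta\ \underbrace{\xi^{-1}\cdots\xi^{-1}}_{n}\ \eta^{-1}
\]
of length $N=2n+2$ over $\Lambda$, and let $w_i=s_1\cdots s_i\in\Gamma$ for $i\in[N]_0$. Then $w_0=1$ and $w_N=a_1\cdots a_n$. The projections of $w_0,\dots,w_N$ to $\Z^2$ go once around an $n\times1$ rectangle. Hence these elements are pairwise distinct, except that $w_0$ and $w_N$ may be equal.

We take new symbols $g_0,\dots,g_N$ and define
\[
 S=S_0\cup\{g_0,\dots,g_N\},\qquad
 T=T_0\cup\{(g_i,1,g_i)\colon i\in[N]_0\}\cup\{(g_{i-1},s_i,g_i)\colon i\in[N]\}.
\]

\begin{lemma}\label{lem:nontrivial}
If $w_N\neq1$, then $(S,T)$ has a realization in a torsion-free group.
\end{lemma}

\begin{proof}
In $\Gamma\times\Z$, map $s\in S_0$ to $(s,0)$ and $g_i$ to $(w_i,1)$. This map is injective and satisfies all triples.
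\end{proof}

If $w_N=1$, we draw the disc bounded by the word on a grid.

\begin{lemma}\label{lem:grid}
If $w_N=1$, then there are integers $m,\ell\ge1$ and maps $h\colon[m]_0\times[\ell]_0\to\Gamma$ and $\iota\colon[\ell]_0\to[N]_0$ such that:
\begin{enumerate}
\item $h(x)^{-1}h(y)\in S_0$ whenever $x$ and $y$ are corners of the same unit square;
\item $\iota(0)=0$, $\iota(\ell)=N$, $\iota(j)-\iota(j-1)\in\{0,1\}$ for $j\in[\ell]$, and $h(0,j)=w_{\iota(j)}$ for $j\in[\ell]_0$;
\item $h(i,0)=h(i,\ell)=h(m,j)=1$ for all $i$ and $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0,\dots,W_m$ be a sequence of words that leads from $s_1\cdots s_N$ to the empty word, where each step inserts or deletes a member of $\mathcal R$. Regard occurrences of letters as tokens, and maintain a list of all tokens created so far. Deleted tokens stay in the list. The tokens of an inserted subword enter the list consecutively, at a place that agrees with their position in the current word. The final list has some length $\ell$, and each $W_i$ is a subsequence of it.

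Let $h(i,j)$ be the product of those among the first $j$ tokens that are present in $W_i$. Let $\iota(j)$ be the number of those among the first $j$ tokens that are present in $W_0$. The second property is immediate. The third holds because every $W_i$ represents $1$ and $W_m$ is empty.

For the first property, $h(i,j-1)$ and $h(i,j)$ differ by at most one letter on the right. One of the words $W_{i-1},W_i$ has the form $\alpha\omega$ and the other the form $\alpha r\omega$ with $r\in\mathcal R$. The first $j$ tokens cut out a pair of prefixes of the form $(\alpha',\alpha')$, $(\alpha,\alpha r')$, or $(\alpha\omega',\alpha r\omega')$, where primes denote prefixes. So $h(i-1,j)$ and $h(i,j)$ differ by at most $\rho$ letters on the right. Any two corners of a square thus differ by at most $\rho+1$ letters.
\end{proof}

\begin{lemma}\label{lem:trivial}
If $w_N=1$, then there is a defective sphere over $(S,T)$.
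\end{lemma}

\begin{proof}
Take the plane grid graph on $[m]_0\times[\ell]_0$ from \cref{lem:grid}, and give its vertices color $2$. Subdivide every edge by a \emph{midpoint} of color $3$. In every face, including the outer one, add a \emph{center} of color $1$ and join it to all grid vertices and midpoints on the boundary of that face. The faces of the grid are bounded by cycles, so the result $\Delta$ is a simple, properly colored plane triangulation. Let $o$ be the center of the outer face.

Let $x_0,x_1,\dots,x_M=x_0$ be the outer cycle of the grid, where $x_j=(0,j)$ for $j\le\ell$, and let $d_j$ be the midpoint of $x_{j-1}x_j$. Set $\iota(j)=N$ for $\ell<j\le M$. Since $w_N=1$, we have $h(x_j)=w_{\iota(j)}$ for all $j\in[M]_0$. We extend $h$ to all vertices of $\Delta$ other than $o$. The center of a square gets the value of one of its corners. A midpoint gets the value of one end of its grid edge, and for $d_j$ we choose the end $x_j$.

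Consider a face of $\Delta$ inside a square, with vertices $v_1,v_2,v_3$ of colors $1,2,3$. We assign to it the triple given by $\tau_{ij}=h(v_i)^{-1}h(v_j)$, which lies in $T_0$ by the first item of \cref{lem:grid}. To the remaining faces we assign, for $j\in[M]$,
\[
 \{o,x_{j-1},d_j\}\mapsto\big(g_{\iota(j-1)},\,h(x_{j-1})^{-1}h(d_j),\,g_{\iota(j)}\big),
 \qquad
 \{o,x_j,d_j\}\mapsto\big(g_{\iota(j)},\,1,\,g_{\iota(j)}\big).
\]
The middle entry of the first triple is $1$ if $\iota(j-1)=\iota(j)$, and $s_{\iota(j)}$ otherwise. So both triples lie in $T$.

An edge $vv'$ that avoids $o$, with $\col(v)<\col(v')$, has the label $h(v)^{-1}h(v')$ in both its faces. The edges $od_j$ with $j\in[M]$ and $ox_j$ with $0<j<M$ have the label $g_{\iota(j)}$ in both their faces. The only other edge is $ox_0$, which has the label $g_0$ in one face and $g_N$ in the other.
\end{proof}

\subsection{Thresholds One and Two}

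For small thresholds, the first power already gives the answer. The argument for $r=2$ reduces to the factorization that Jansen and Nederlof~\cite{JN} use for coloring.

\begin{lemma}\label{lem:small}
For $r\in\{1,2\}$, we have $\mimsup(A)\le r$ if and only if $\him(A)\le r$.
\end{lemma}

\begin{proof}
The forward direction follows from \cref{lem:him}. For the converse, we delete all zero rows and columns, which changes neither parameter, and we may assume that some entries remain. If $\him(A)\le1$, then all of them are ones, since a zero at $(x,y)$ would give a ladder $(x,y'),(x',y)$. Hence $\mimsup(A)=1$.

Now let $\him(A)\le2$, and let $Z(y)$ be the set of rows killed by $y$. Suppose that $x_1\in Z(y)\cap Z(y')$ and $x_2\in Z(y')\setminus Z(y)$. Choosing $y_1$ and $x_3$ with $A(x_1,y_1)=A(x_3,y')=1$ gives the ladder $(x_1,y_1),(x_2,y),(x_3,y')$, a contradiction. So any two sets $Z(y)$ are equal or disjoint.

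Give the distinct sets $Z(y)$ distinct elements of an infinite cyclic group, and let $h_y$ be the element of $Z(y)$. Let $g_x$ be the element of the set that contains $x$, or an unused element if there is no such set. Then $u(x)=(g_x,-1)$ and $v(y)=(1,h_y)$ form a $2$-factorization, and \cref{lem:factorization} applies.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
For $r\le2$, it suffices by \cref{lem:small} to search for a ladder of length $r+1$, which takes polynomial time.

Let $r\ge3$. The problem is in $\Pi^0_1$, since $\mimsup(A)>r$ holds exactly if $\mim(A^{\otimes k})>r^k$ for some $k$. For hardness, we construct $(S,T)$ from the word $a_1\cdots a_n$ as above and output $A'=A(S,T)\oplus I_{r-3}$, where $I_{r-3}$ is an identity matrix.

Suppose that the word is not trivial in $\Gamma_0$. By \cref{lem:nontrivial,lem:three}, the matrix $A(S,T)$ has a $3$-factorization over a torsion-free group. Adding $r-3$ coordinates for the identity block gives an $r$-factorization of $A'$. So $\mimsup(A')\le r$ by \cref{lem:factorization}.

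Suppose that the word is trivial. By \cref{lem:trivial,thm:lower}, the pair $(A(S,T)^{\otimes k},3^k)$ has a surplus for some $k$. With the identity block as padding, we have $(A(S,T),3)\preceq(A',r)$. By \cref{lem:order}, the pair $((A')^{\otimes k},r^k)$ has a surplus, so $\mimsup(A')>r$. The claim now follows from \cref{thm:boone}.
\end{proof}

In particular, there is no computable bound, in terms of the size of $A$, on the first $k$ at which $\mim(A^{\otimes k})$ exceeds $3^k$.

We record one more consequence. The \emph{support rank} of $A$ over a field is the least rank of a matrix over this field that has the same zero entries as $A$. It bounds $\mimsup(A)$ from above, and it is the base achieved by the rank-based algorithm for cutwidth~\cite{GMNPR}. The two can differ even when $\mimsup(A)$ is a small integer.

\begin{corollary}\label{cor:support}
There is a matrix $A$ with $\mimsup(A)=3$ whose support rank is at least $4$ over every field.
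\end{corollary}

\begin{proof}
It is decidable whether a given matrix has support rank at most $3$ over some field, because the first-order theory of algebraically closed fields is decidable. If the corollary were false, this condition would be equivalent to $\mimsup(A)\le3$ for all matrices $A=A(S,T)$. The proof of \cref{thm:main} shows that the latter is undecidable for these matrices.
\end{proof}

\section{Sperner Capacity}\label{sec:sperner}

Let $D$ be a finite digraph without loops. A set $\mathcal C\subseteq V(D)^k$ is a \emph{Sperner code} if for every ordered pair $(x,y)$ of distinct words in $\mathcal C$ there is an $i\in[k]$ such that $(x_i,y_i)$ is an arc. Let $M(D,k)$ be the largest size of such a code. The Sperner capacity of $D$ is $\Sigma(D)=\sup_k M(D,k)^{1/k}$, and this supremum is also the limit, by Fekete's lemma. If $D$ is symmetric, then $\Sigma(D)$ is the Shannon capacity of the complement of the underlying graph.

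\begin{proof}[Proof of \cref{thm:sperner}]
Membership in $\Pi^0_1$ follows as before. Given a matrix $A$, let $D_A$ be the digraph whose vertices are the pairs $(x,y)$ with $A(x,y)=1$, with an arc from $(x,y)$ to $(x',y')$ whenever $A(x,y')=0$. It has no loops. Words of length $k$ over $V(D_A)$ correspond to the ones of $A^{\otimes k}$. An ordered pair of words forms an arc in some coordinate exactly if the column of the second word kills the row of the first. Thus Sperner codes are the same as induced matchings, and $\Sigma(D_A)=\mimsup(A)$. Now apply \cref{thm:main}.
\end{proof}

In \emph{mismatched decoding}, one is given a discrete memoryless channel and a non-negative metric $q(x,y)$. On receiving $y$, the decoder must return the codeword $x$ that maximizes $\prod_i q(x_i,y_i)$, and ties count as errors. The \emph{mismatch capacity} is the supremum of the rates achievable with vanishing error probability. Csisz\'ar and Narayan~\cite{CN} observed that it includes Sperner capacity as a special case.

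\begin{corollary}
It is undecidable whether the mismatch capacity of a given channel and metric is at most $\log3$, even for noiseless channels and 0/1 metrics.
\end{corollary}

\begin{proof}
Given $D$, take the noiseless channel on $V(D)$. Let $q(x,y)=0$ if $(x,y)$ is an arc, and $q(x,y)=1$ otherwise. A codeword $y$ is decoded correctly exactly if every other codeword $x$ has a coordinate in which $(x_i,y_i)$ is an arc. So a Sperner code is decoded without error, and the correctly decoded words of any code form a Sperner code. Hence the mismatch capacity is $\log\Sigma(D)$, and \cref{thm:sperner} applies.
\end{proof}

\section{Conclusion and Future Work}\label{sec:conclusion}

For an individual problem, the number of states per cut edge can often be found by charging states to edges and examining the few pieces that exceed their charge. We have shown that this cannot be turned into a general procedure, already for a single binary relation and three states per edge. The smallest offending piece may be uncomputably large. This does not refute the conjecture of Groenland et al.~\cite{GMNPR}, since an algorithm may attain a base that we cannot determine.

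Several questions remain. (i) Is it decidable whether the Shannon capacity of an undirected graph is at most a given integer? Our ladders need each zero in only one direction, and we do not know a symmetric substitute for \cref{lem:C}. (ii) Can $\mimsup$ be approximated to any prescribed precision? (iii) For the matrices of \cref{thm:upper}, can representative sets of size $3^k$ be computed in time close to linear in the size of the given family? Rank over a field does not explain why these sets exist, which makes the matrices a natural test case for the conjecture.

\end{document}
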